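# Kac–Moody Lie groups, the Toda flow, and ℤ-gradations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every symmetrizable Kac–Moody algebra, the smooth completion of its unitary form is the Lie algebra of a regular Fréchet Lie group. The charts come from the Toda flow, which diagonalizes perturbations of the grading operator. We determine the homotopy type, the compact subgroups and the irreducible positive energy representations of this group. In indefinite type we classify all ℤ-gradations of the smooth algebra. The construction also gives a Lie group for the unitary form of the Monster Lie algebra.

## 1. Introduction

### The problem and earlier work

Nirov and Razumov [NR] classify the integrable ℤ-gradations, with finite-dimensional grading subspaces, of smooth twisted loop algebras. They use smooth loops rather than Laurent polynomials because the smooth algebra has a Lie group. Loop algebras are the affine case of Kac–Moody theory. The basic question is whether such Lie groups exist beyond that case, for instance for $E_{10}$.

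The best previous results are as follows.

* In affine type there are Fréchet Lie groups, built from the realization by loops (Pressley–Segal [PS]; see also Freyn [F]). No such realization is known in indefinite type.
* In general there is the minimal Kac–Moody group and its unitary form $K_{\min}$ (Kac–Peterson [KP2]). These are topological groups.
* Kac and Peterson [KP1] established the unitary structure of the algebra and of its highest weight modules. Suto [S] and Rodriguez-Carrington [R] exponentiated completions of the unitary form to groups of operators.
* Leslie [L] obtained a Lie group of paths in a completion, and a diffeological quotient of it.
* For the Monster Lie algebra, Carbone, Jurisich and Murray [CJM] constructed "Lie group analogs" by algebraic methods.

The Kac–Moody results are surveyed in the 2026 monograph of Glöckner and Neeb [GN, Remark 15.7.8]. To my knowledge, no Lie group modelled on a locally convex space has been constructed for a completion of an indefinite Kac–Moody algebra or of its unitary form.

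### Notation and results

Let $A$ be a symmetrizable generalized Cartan matrix on a finite set $I$. Let $\mathfrak g=\mathfrak g(A)$, with $\mathfrak h,e_i,f_i,\alpha_i,\alpha_i^\vee,\rho,\nu$, Weyl group $W$ and standard invariant form $(\cdot|\cdot)$ as in [K]. Fix a lattice $\mathfrak h_{\mathbb Z}\subset\mathfrak h_{\mathbb R}$ which has a basis containing the $\alpha_i^\vee$ and on which the $\alpha_i$ are integral. Let $P$ be the dual lattice and $P_+$ its dominant weights.

Choose $d\in\mathfrak h_{\mathbb R}$ with all $\alpha_i(d)=1$. It defines the gradation $\mathfrak g=\bigoplus\mathfrak g_n$ by height. Let $*$ be the antilinear anti-involution that fixes $\mathfrak h_{\mathbb R}$ and has $e_i^*=f_i$. The form $\langle x,y\rangle=(x|y^*)$ is positive definite on root spaces [K, Thm 11.7]. On $\mathfrak h$ we replace it by any inner product that is real on $\mathfrak h_{\mathbb R}$. With $\langle n\rangle=1+|n|$, put
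$$\mathfrak g^\infty=\Big\{\sum x_n:\ \sum\langle n\rangle^s\|x_n\|<\infty\text{ for all }s\Big\},\qquad \mathfrak k=\{x\in\mathfrak g^\infty:x^*=-x\},\qquad \mathfrak p=i\mathfrak k .$$
In affine type, $\mathfrak g^\infty$ is the algebra of [NR] with the central element and the derivation adjoined. Smoothness and regularity are meant in Milnor's sense [M].

**Theorem A.** *There is a connected regular Fréchet Lie group $K$ with Lie algebra $\mathfrak k$, with the following properties.*

1. *$K_{\min}$ is a dense subgroup, and $K_{\min}\to K$ is a weak homotopy equivalence.*
2. *Each $L(\Lambda)$, $\Lambda\in P_+$, integrates to an irreducible unitary representation of $K$. These are exactly the irreducible unitary representations with dense smooth vectors in which $d$ is bounded above.*

Call $J\subset I$ *spherical* if $W_J$ is finite. Then the torus $T=\exp(i\mathfrak h_{\mathbb R})$ and the groups $SU(2)_j$, $j\in J$, generate a compact Lie group $K_J\subset K_{\min}$. Write $J(h)=\{i:\alpha_i(h)=0\}$ and
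$$\mathcal C=\{h\in\mathfrak h_{\mathbb R}:\ \alpha_i(h)\ge0\text{ for all }i,\ J(h)\text{ spherical}\}.$$

**Theorem B.** *The set $\Omega=\operatorname{Ad}(K)\mathcal C$ is an open convex cone in $\mathfrak p$. Each orbit in $\Omega$ meets $\mathcal C$ exactly once, and the stabilizer of $h\in\mathcal C$ is $K_{J(h)}$. Every compact subgroup of $K$ is conjugate into some $K_J$ with $J$ spherical.*

As in [NR], a *ℤ-gradation* of $\mathfrak g^\infty$ is a family of closed subspaces $G_k$ with $[G_k,G_l]\subset G_{k+l}$, such that every element is uniquely an absolutely convergent sum $\sum\xi_k$ with $\xi_k\in G_k$. It is *integrable* if $(t,\xi)\mapsto\sum e^{ikt}\xi_k$ is smooth. For $\mathbf s\in\mathbb Z^I$, the gradation of *type* $\mathbf s$ consists of the eigenspaces of $\operatorname{ad}h$, where $h\in\mathfrak h_{\mathbb R}$ and $\alpha_i(h)=s_i$.

**Theorem C.** *Let $A$ be indecomposable of indefinite type. Every ℤ-gradation of $\mathfrak g^\infty$ is $K$-conjugate to one of type $\mathbf s$, and so is integrable. Those with finite-dimensional grading subspaces are classified up to $K$-conjugacy, without repetition, by the types $\pm\mathbf s$ with $\mathbf s\in\mathbb Z_{\ge0}^I$ and $\{i:s_i=0\}$ spherical.*

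The existence of $K$ follows from a general criterion, Theorem 5.1, which also covers the Monster Lie algebra. Passing to a real form is necessary: Proposition 8.2 excludes complex Lie groups with a smooth exponential function in indefinite type. Non-symmetrizable matrices are not treated.

## 2. First-order Lie algebras

The letter $C$ denotes constants that may change from line to line. Graded spaces are ℤ-graded, have finite-dimensional components, and carry an inner product for which the components are orthogonal. On such a space $V$ put
$$\lambda|_{V_n}=\langle n\rangle,\qquad \|v\|_s=\|\lambda^sv\|,\qquad |v|_s=\sum\langle n\rangle^s\|v_n\|.$$
Then $\|v\|_s\le|v|_s\le C\|v\|_{s+1}$. The completion for these norms is a Fréchet space $V^\infty$ whose bounded sets are relatively compact.

Let $\mathfrak g$ be a graded complex Lie algebra with an isometric antilinear involution such that $[x,y]^*=[y^*,x^*]$. Assume that:

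* $\mathfrak h=\mathfrak g_0$ is abelian and contains $d=d^*$ with $[d,x]=nx$ on $\mathfrak g_n$;
* $\operatorname{ad}h$ is self-adjoint for $h$ in $\mathfrak h_{\mathbb R}=\{h\in\mathfrak h:h=h^*\}$.

A graded module $V$ is *first-order* if, for $x\in\mathfrak g_m$, $v\in V_n$ and $v'\in V_{m+n}$,
$$\|xv\|\le C(\langle m\rangle+\langle n\rangle)\|x\|\|v\|,\tag{1}$$
$$|\langle xv,v'\rangle-\langle v,x^*v'\rangle|\le C\langle m\rangle\|x\|\|v\|\|v'\|.\tag{2}$$
We call $\mathfrak g$ *first-order* if its adjoint module is. The model is the Witt algebra with the $L_n$ orthonormal. Define $\mathfrak k$ and $\mathfrak p$ as above, and put $\mathfrak t=i\mathfrak h_{\mathbb R}$.

**Lemma 2.1.** *In a first-order module:*

* (a) $\|xv\|_s\le C|x|_{|s|+1}\|v\|_{s+1}$ *for $s\in\mathbb R$;*
* (b) $\|[\lambda^s,x]v\|_0\le C_s|x|_{s+2}\|v\|_s$ *for $s\ge0$;*
* (c) $|\operatorname{Re}\langle\lambda^sxv,\lambda^sv\rangle|\le C_s|x|_{s+2}\|v\|_s^2$ *for $s\ge0$ and $x\in\mathfrak k$.*

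*Proof.* For (a) and (b) it suffices to take $x\in\mathfrak g_m$ and $v\in V_n$. Put $a=\langle m+n\rangle$ and $b=\langle n\rangle$, so that $a/b$ and $b/a$ are at most $\langle m\rangle$. Then (1) gives (a). For (b), combine (1) with
$$|a^s-b^s|\le s\langle m\rangle^sb^s\frac{|m|}{\min(a,b)},\qquad \langle m\rangle+\langle n\rangle\le3\langle m\rangle\min(a,b).$$
If $x^*=-x$, then (2) gives $|\operatorname{Re}\langle xu,u\rangle|\le C|x|_1\|u\|_0^2$. Take $u=\lambda^sv$ and use (b) to get (c). ∎

So for first-order $\mathfrak g$, the space $\mathfrak g^\infty$ is a Fréchet Lie algebra acting continuously on $V^\infty$. Estimates of the next kind go back to [KP1]. We include a proof.

**Lemma 2.2.** *The algebra $\mathfrak g(A)$ is first-order. So is each module $L(\Lambda)$, $\Lambda\in P_+$, graded with its highest weight vector $v_\Lambda$ in degree $0$.*

*Proof.* Let $(e_b)$ be an orthonormal basis of $\mathfrak n_+$ consisting of root vectors. In a highest weight module of highest weight $\Lambda$, the Casimir identity [K, Cor. 2.6] says that
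$$2\sum_b e_b^*e_b\,v=\big((\Lambda+2\rho|\Lambda)-(\mu+2\rho|\mu)\big)v\tag{3}$$
for $v$ of weight $\mu$.

The module $L(\Lambda)$ is unitary [K, Thm 11.7], so (2) is trivial. For $v$ of degree $n$, (3) gives $\sum\|e_bv\|^2\le C\langle n\rangle^2\|v\|^2$. This proves (1) for $m>0$. The case $m<0$ follows by taking adjoints, and $m=0$ is clear.

For $\mathfrak g$ itself, apply (3) to $yv_0$ in the Verma module of highest weight $0$, where $y\in\mathfrak g_{-\alpha}$ and $\alpha>0$. Let $(\cdot)_-$ denote projection to negative degrees. The tensor $\sum e_b^*\otimes[e_b,y]_-$ is antisymmetric, by invariance of the form. Hence, as in [K, Lemma 11.6],
$$\sum_b[e_b^*,[e_b,y]_-]=\big(2(\rho|\alpha)-(\alpha|\alpha)\big)y.\tag{4}$$
It follows that $\sum\|[e_b,y]_-\|^2\le Cn^2\|y\|^2$ for $y\in\mathfrak g_{-n}$, $n>0$.

Now consider the alternating form $([x,y]|z)$ on homogeneous unit vectors whose degrees add to zero. If no degree is zero, we may apply $*$ and permute so that only $y$ has negative degree. The last inequality then bounds the form by $C|\deg y|$. If some degree is zero, the form is at most $C\max\langle\deg\rangle$, because $\|\alpha\|\le C|\alpha(d)|$ for roots. This proves (1).

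The left side of (2) vanishes unless $n=0$ or $m+n=0$. In those cases (2) follows from (1). ∎

## 3. Linear evolution

In Sections 3–5, $\mathfrak g$ is any first-order Lie algebra. Fix a set $\mathcal V$ of first-order modules, containing the adjoint module, such that no nonzero element of $\mathfrak h$ kills all of them. Then $\mathfrak g^\infty$ acts faithfully on this family, since the centralizer of $d$ is $\mathfrak h$.

Let $\mathcal X=L^1([0,\infty),\mathfrak k)$, the Fréchet space of paths that are integrable in every norm.

**Lemma 3.1.** *Let $V$ be first-order and $r\in[0,\infty]$. For $x\in\mathcal X$, $f\in L^1([0,\infty),V^\infty)$ and $v\in V^\infty$, the equation*
$$u(t)=v+\int_r^t(xu+f)$$
*has a unique solution $u=S_r(x,f,v)\in C([0,\infty],V^\infty)$. The map $S_r$ is smooth, and for $s\ge0$*
$$\sup_t\|u(t)\|_s\le\exp\Big(C_s\int|x|_{s+2}\Big)\Big(\|v\|_s+\int\|f\|_s\Big).\tag{5}$$

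*Proof.* Lemma 2.1(c) and Gronwall's inequality give (5), and hence uniqueness.

Let $p_N$ project onto the degrees $|n|\le N$. The finite-dimensional equation $u_N'=p_N(xu_N+f)$, $u_N(r)=p_Nv$, has a solution, which also satisfies (5). This solution solves the original equation with data $p_Nv$ and $f-(1-p_N)(xu_N+f)$. These data converge to $v$ and $f$, since $\|(1-p_N)y\|_s\le N^{-1}\|y\|_{s+1}$. Applying (5) to differences shows that $u_N$ converges to a solution.

By uniqueness,
$$S_r(x+z,f,v)-S_r(x,f,v)=S_r\big(x+z,\ zS_r(x,f,v),\ 0\big).$$
Together with (5) and linearity in $(f,v)$, this shows that $S_r$ is $C^1$, with $x$-derivative $S_r(x,zS_r(x,f,v),0)$. The differential is thus a composite of $S_r$ and continuous multilinear maps. By induction $S_r$ is smooth. ∎

Put $U_x(t)v=S_0(x,0,v)(t)$ and $E(x)=U_x(\infty)$. We regard these as families of operators, one on each $V^\infty$ with $V\in\mathcal V$. Solving backwards shows that they are invertible.

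**Definition.** $K$ is the group generated by the $E(x)$, $x\in\mathcal X$. Its action on $\mathfrak g^\infty$ is written $\operatorname{Ad}$. For $x\in\mathfrak k$ put $\exp x=E(x1_{[0,1]})$.

By uniqueness of solutions, each $\operatorname{Ad}(k)$ commutes with $*$, and
$$k(yv)=(\operatorname{Ad}(k)y)(kv).$$
By (5), each $k$ is bounded for every $\|\cdot\|_s$ with $s\ge0$. It is unitary on unitary modules.

Let $M$ be a Fréchet manifold. Call $f:M\to K$ *admissible* if:

* the maps $(p,v)\mapsto f(p)^{\pm1}v$ are smooth for every $V\in\mathcal V$;
* there is a smooth $\mathfrak k$-valued one-form $\delta f$ such that $\partial_\xi(fv)=\delta f(\xi)\,fv$ for all tangent vectors $\xi$ and all $v$.

The form $\delta f$ is unique by faithfulness, so admissibility is a local property. Constant maps are admissible. Admissibility is preserved by smooth changes of parameter. It is also preserved by products and inverses, with
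$$\delta(fg)=\delta f+\operatorname{Ad}(f)\delta g,\qquad\delta(f^{-1})=-\operatorname{Ad}(f^{-1})\delta f.$$

**Lemma 3.2.** *The map $E:\mathcal X\to K$ is admissible.*

*Proof.* The first condition follows from Lemma 3.1 with $r=0$ and $r=\infty$. Given $z\in\mathcal X$, let $\eta$ solve $\eta'=[x,\eta]+z$, $\eta(0)=0$. It takes values in $\mathfrak k$ and depends smoothly on $(x,z)$. For $u=U_xv$ we have $(\eta u)'=x(\eta u)+zu$. So the derivative of $E(x)v$ in the direction $z$ is $\eta(\infty)E(x)v$. ∎

## 4. The Toda flow

Call $h_0\in\mathfrak h_{\mathbb R}$ *elliptic* if, for some $c>0$ and all large $|n|$, the eigenvalues of $\operatorname{ad}h_0$ on $\mathfrak g_n$ have modulus at least $c\langle n\rangle$. Its centralizer $\mathfrak l$ is then finite-dimensional. The element $d$ is elliptic.

**Theorem 4.1.** *Let $h_0$ be elliptic. There are $\varepsilon>0$ and an admissible map*
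$$\sigma:\ \mathcal O=\{X\in\mathfrak p:|X-h_0|_0<\varepsilon\}\to K$$
*such that $q(X)=\operatorname{Ad}(\sigma(X))X$ lies in $\mathfrak l$, and $\sigma=1$ on $\mathcal O\cap\mathfrak l$. The map $q$ extends smoothly to the corresponding ball in the $|\cdot|_0$-completion of $\mathfrak p$.*

We use the Toda flow, which diagonalizes symmetric matrices [DNT]. We solve it in norms like those used by Lei and Lin [LL] for the Navier–Stokes equations.

*Proof.* Put $H=\operatorname{sgn}(\operatorname{ad}h_0)$, $D=|\operatorname{ad}h_0|$ and $\Pi=H^2$. Thus $\Pi$ is the orthogonal projection with kernel $\mathfrak l$. After decreasing $c$, we have $D\ge c\langle n\rangle$ on $\Pi\mathfrak g_n$ for every $n$. Since $(Hx)^*=-H(x^*)$, the operator $H$ maps $\mathfrak p$ to $\mathfrak k$.

For $X=h_0+Y$, the Toda equation $X'=[HX,X]$ reads $Y'=-DY+[HY,Y]$. With $Y(0)=y$, this is
$$Y=e^{-tD}y+Q(Y,Y),\qquad Q(Y,Z)(t)=\int_0^te^{-(t-\tau)D}[HY,Z](\tau)\,d\tau.\tag{6}$$

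For $s\ge0$ and $R\ge1$, consider the weight $\omega(n)=(1+|n|/R)^s$. Put
$$|x|_\omega=\sum\omega(n)\|x_n\|,\qquad|x|'_\omega=\sum\langle n\rangle\omega(n)\|x_n\|.$$
Let $\mathcal B_\omega$ be the Banach space of continuous paths in the $|\cdot|_\omega$-completion of $\mathfrak p$ with finite norm
$$N_\omega(Y)=\sup_{t\ge0}|Y|_\omega+\int_0^\infty|\Pi Y|'_\omega\,dt.$$
The lower bound on $D$ gives $N_\omega(e^{-tD}y)\le(1+c^{-1})|y|_\omega$.

We have $\omega(m+n)\le\omega(m)\omega(n)$, and $\mathfrak l$ lies in finitely many degrees. So (1) gives
$$|[HY,Z]|_\omega\le C\big(|\Pi Y|'_\omega|Z|_\omega+|Y|_\omega|\Pi Z|'_\omega\big).$$
Hence there is a constant $C_1$, **independent of $s$ and $R$**, such that
$$N_\omega(e^{-tD}y)\le C_1|y|_\omega,\qquad N_\omega(Q(Y,Z))\le C_1N_\omega(Y)N_\omega(Z).$$

Set $\varepsilon=1/(8C_1^2)$. If $|y|_\omega<\varepsilon$, the right side of (6) maps the closed ball of radius $1/(4C_1)$ in $\mathcal B_\omega$ into its interior, with Lipschitz constant $1/2$. So it has a unique fixed point there. By the Banach implicit function theorem, the fixed point depends smoothly on $y$.

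Now let $y\in\mathfrak p$ satisfy $|y|_0<\varepsilon$. For any $s$, dominated convergence gives an $R$ with $|y|_\omega<\varepsilon$. By uniqueness, the fixed point for this weight equals the one for $\omega=1$. Since $|\cdot|_\omega$ is equivalent to $|\cdot|_s$, the path $Y$ is continuous in $\mathfrak p$, and $y\mapsto HY$ is a smooth map into $\mathcal X$.

Define $\sigma(h_0+y)=E(HY)$, which is admissible by Lemma 3.2. Uniqueness in Lemma 3.1 gives $h_0+Y(t)=U_{HY}(t)(h_0+y)$. This converges to $q(h_0+y)$ as $t\to\infty$. The limit lies in $\mathfrak l$ because $\Pi Y$ is integrable. Explicitly,
$$q(h_0+y)=h_0+(1-\Pi)\Big(y+\int_0^\infty[HY,Y]\,dt\Big),$$
which is smooth for the norm $|\cdot|_0$. Finally, if $y\in\mathfrak l$, then $Y$ is constant and $HY=0$. ∎

## 5. The Lie group

**Theorem 5.1.** *For every first-order Lie algebra and every family $\mathcal V$ as in Section 3, the group $K$ is a connected regular Fréchet Lie group with Lie algebra $\mathfrak k$. A map into $K$ is smooth if and only if it is admissible. In particular, $K$ acts smoothly on each $V^\infty$.*

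*Proof.* **A parametrization.** Apply Theorem 4.1 to $h_0=d$, so that $\mathfrak l=\mathfrak h$. Near $d$, the map $q$ restricts to the identity on $\mathfrak h_{\mathbb R}$. The Banach implicit function theorem therefore gives an open neighbourhood $\mathcal O'\subset\mathcal O$ of $d$, an open neighbourhood $B_1$ of $0$ in $\Pi\mathfrak p$, and a smooth map $b:B_1\to\mathcal O'$ with
$$\Pi b(y)=y,\qquad b(0)=d,\qquad\mathcal O'\cap q^{-1}(d)=b(B_1).$$
The finite-dimensional algebra $\mathfrak t$ acts faithfully on a finite sum of spaces $V_n$. So $\exp$ is injective on an open neighbourhood $B_2$ of $0$ in $\mathfrak t$. Define
$$\Phi:B_1\times B_2\to K,\qquad\Phi(y,\tau)=\sigma(b(y))^{-1}\exp\tau.$$
This map is admissible, and $\Phi(0,\tau)=\exp\tau$. It is injective because $\operatorname{Ad}(\Phi(y,\tau))d=b(y)$.

**Claim.** *If $f:M\to K$ is admissible, then $f^{-1}(\operatorname{im}\Phi)$ is open and $\Phi^{-1}\circ f$ is smooth on it.*

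Suppose $f(p_0)=\Phi(y_0,\tau_0)$. On a convex coordinate neighbourhood of $p_0$, the element $X(p)=\operatorname{Ad}(f(p))d$ lies in $\mathcal O'$. The map $g=\sigma(X)f$ is admissible, and $\operatorname{Ad}(g)d=q(X)$. Differentiating gives
$$\partial_\xi\, q(X)=[\delta g(\xi),q(X)].$$
The left side lies in $\mathfrak g_0$. The right side has no component in $\mathfrak g_0$, because $q(X)\in\mathfrak g_0$ and $\mathfrak g_0$ is abelian. So both sides vanish.

It follows that $q(X)=d$, that $X=b(\Pi X)$, and that $\delta g$ takes values in $\mathfrak t$. Integrating along segments from $p_0$ gives
$$g(p)=\exp\tau(p),\qquad\tau(p)=\tau_0+\int_{[p_0,p]}\delta g.$$
Hence $f(p)=\Phi(\Pi X(p),\tau(p))$ near $p_0$. This proves the claim.

**The manifold.** By the claim, the translates $k\Phi$, $k\in K$, form a smooth atlas, and the smooth maps into $K$ are exactly the admissible ones. The manifold is Hausdorff because the continuous maps $k\mapsto kv$ separate points. The map $(k,l)\mapsto kl^{-1}$ is admissible, hence smooth. The group is connected because the connected set $E(\mathcal X)$ contains $1$ and generates it.

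**The Lie algebra.** Let $\kappa:T_1K\to\mathfrak k$ be the value of $\delta(\mathrm{id})$ at $1$. The curves $\exp tx$ show that $\kappa$ is onto.

Suppose $\kappa$ kills the tangent vector with $\Phi$-coordinates $(\dot y,\dot\tau)$. Differentiating $\Pi\operatorname{Ad}(\Phi(y,\tau))d=y$ gives $\dot y=0$. Then $\dot\tau=0$, since $\Phi(0,\tau)=\exp\tau$. By the open mapping theorem, $\kappa$ is a topological isomorphism.

Since $\delta(kfk^{-1})=\operatorname{Ad}(k)\delta f$, the map $\kappa$ carries the adjoint action of the Lie group to $\operatorname{Ad}$. Differentiating in $k$ shows that $\kappa$ preserves brackets.

**Regularity.** Let $x:[0,1]\to\mathfrak k$ be smooth. The curve $t\mapsto U_x(t)=E\big(t\,x(t\,\cdot)1_{[0,1]}\big)$ is smooth and has right logarithmic derivative $x$. Its endpoint $E(x1_{[0,1]})$ depends smoothly on $x$. ∎

**Corollary 5.2.** *The smooth completion of the unitary form of the Monster Lie algebra is the Lie algebra of a regular Fréchet Lie group. The Monster acts faithfully on this group by automorphisms.*

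*Proof.* We use these facts from [B]. The algebra is a generalized Kac–Moody algebra with two-dimensional Cartan subalgebra and trivial centre. Its roots are $\pm(1,-1)$ and the $(a,b)\in\mathbb Z^2$ with $ab>0$. They have finite multiplicities and norms $-2ab$. The simple roots are those of the form $(1,b)$. The contravariant form is positive definite on root spaces.

Grade the algebra by $2a+b$. The components are finite-dimensional, $\mathfrak g_0$ is the Cartan subalgebra, and $\|\alpha\|\le C|\deg\alpha|$ for roots.

Identity (4) involves only finitely many simple root vectors at a time, and the Casimir identity holds for every finite symmetric matrix. So (4) holds here, with $2(\rho|\sum k_i\alpha_i)$ read as $\sum k_i(\alpha_i|\alpha_i)$. This sum is at most $2\deg\alpha$. The proof of Lemma 2.2 now shows that the algebra is first-order.

Apply Theorem 5.1 with the adjoint module alone. The Monster acts faithfully by graded isometric $*$-automorphisms. Conjugation by these preserves $K$ and preserves admissibility. ∎

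## 6. Density and representations

From now on $\mathfrak g=\mathfrak g(A)$, and $\mathcal V$ consists of $\mathfrak g$ and all $L(\Lambda)$, $\Lambda\in P_+$. Lemma 2.2 and Theorem 5.1 give the Lie group $K$ of Theorem A.

The group $K_{\min}$ acts faithfully on these modules, so it is the subgroup of $K$ generated by $T$ and the $SU(2)_i$. The inclusion is continuous, since $K_{\min}$ is the amalgam of the compact groups $K_J$ in the category of topological groups ([KP2]; [Ki, §2]).

**Density.** Let $\overline K$ be the closure of $K_{\min}$, and put $\mathfrak m=\{x\in\mathfrak k:\exp\mathbb Rx\subset\overline K\}$. This set is closed, and stable under real scalars and under $\operatorname{Ad}\overline K$. Approximation by step functions shows that $E(z)\in\overline K$ for every continuous $z:[0,1]\to\mathfrak m$. Now
$$\exp(-x)\exp(x+y)=E(z),\qquad z(t)=\operatorname{Ad}(\exp(-tx))y\quad(0\le t\le1).$$
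So $\mathfrak m$ is a closed subspace, and by invariance a subalgebra. It contains $\mathfrak t$ and the $\mathfrak{su}(2)_i$, which generate a dense subalgebra. Thus $\mathfrak m=\mathfrak k$. Step functions are dense in $\mathcal X$, so $\overline K=K$.

**Proof of Theorem A(2).** The group $K$ acts smoothly and isometrically on $L(\Lambda)^\infty$, hence unitarily on its Hilbert completion. A projection commuting with $K$ preserves the finite-dimensional weight spaces and commutes with $\mathfrak g$. So the representation is irreducible.

Conversely, let $\pi$ be as in the statement. Averaging over $T$ gives a nonzero smooth weight vector. Since $d$ is bounded above, repeated application of the $e_i$ leads to a nonzero smooth weight vector killed by all $e_i$. It generates a unitary highest weight module, which is some $L(\Lambda)$ with $\Lambda\in P_+$. Let $\iota$ be the resulting isometry of Hilbert spaces.

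For a smooth vector $u$, continuity gives
$$\langle d\pi(x)u,\iota v\rangle+\langle u,\iota xv\rangle=0\qquad(x\in\mathfrak k,\ v\in L(\Lambda)^\infty).$$
So $k\mapsto\langle\pi(k)u,\iota kv\rangle$ has zero derivative and is constant. Hence $\iota$ intertwines the two representations. It is onto because $\pi$ is irreducible. ∎

## 7. The invariant cone

We describe $\Omega$ by an operator inequality, in the spirit of the theory of semibounded representations [N].

Choose regular dominant weights $\Lambda_1,\dots,\Lambda_r$ that form a basis of $\mathfrak h_{\mathbb R}^*$, and put $V=\bigoplus L(\Lambda_a)$. Let $\Omega'$ be the set of $X\in\mathfrak p$ for which there are $\varepsilon,C>0$ with
$$\langle Xv,v\rangle\le-\varepsilon\|v\|_{1/2}^2+C\|v\|_0^2\qquad(v\in V^\infty).\tag{7}$$
This is a convex cone. It is $K$-invariant, because elements of $K$ are unitary and bounded for $\|\cdot\|_{1/2}$. Lemma 2.1(a) gives $|\langle Yv,v\rangle|\le C|Y|_{3/2}\|v\|_{1/2}^2$. So $\Omega'$ is open, and the constants in (7) can be chosen locally uniformly.

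### Proof of Theorem B

**Step 1: elements of $\mathcal C$ are elliptic and lie in $\Omega'$.** An element $h\in\mathcal C$ is interior to the Tits cone [K, Prop. 3.12]. So $h-\varepsilon d=wh'$ for some $\varepsilon>0$, $w\in W$ and dominant $h'$.

For every weight $\mu$ of $L(\Lambda_a)$ we get $\mu(h)\le\varepsilon\mu(d)+\Lambda_a(h')$, which gives (7). Also $w^{-1}\alpha>0$, and hence $\alpha(h)\ge\varepsilon\alpha(d)$, for all but finitely many positive roots. So $h$ is elliptic. Its centralizer is the complexified Lie algebra $\mathfrak l_J$ of $K_J$, where $J=J(h)$. In particular $\Omega\subset\Omega'$.

**Step 2: uniqueness.** If $X=\operatorname{Ad}(k)h$ with $h\in\mathcal C$, then
$$\Lambda_a(h)=\sup\{\langle Xv,v\rangle:v\in L(\Lambda_a)^\infty,\ \|v\|_0=1\}.\tag{8}$$
So $h=h(X)$ is determined by $X$.

**Step 3: $\Omega$ is open.** Let $h\in\mathcal C$ and $J=J(h)$. Theorem 4.1 conjugates any $X$ near $h$ to a Hermitian element of $\mathfrak l_J$ near $h$. The compact group $K_J$ fixes $h$. It conjugates this element to some $h'\in\mathfrak h_{\mathbb R}$ near $h$ with $\alpha_j(h')\ge0$ for $j\in J$. The other simple roots stay positive on $h'$, so $h'\in\mathcal C$. Thus $\Omega$ is open and $X\mapsto h(X)$ is continuous.

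**Step 4: $\Omega$ is closed in $\Omega'$.** Let $X_j=\operatorname{Ad}(k_j)h_j\to X\in\Omega'$, with $h_j\in\mathcal C$. The supremum in (8) for $X_j$ is bounded above by (7), and below by testing on $v_{\Lambda_a}$. So the $h_j$ are bounded, and we may assume $h_j\to h$ with $h$ dominant.

We first show that $h\in\mathcal C$. Otherwise there are infinitely many distinct weights $w\Lambda_1$ with $w\in W_{J(h)}$. Let $F$ be spanned by weight vectors for $N$ of them. For large $j$ we have $\langle h_jv,v\rangle\ge(\Lambda_1(h)-1)\|v\|_0^2$ on $F$. By (7), $\|v\|_{1/2}^2\le M\|v\|_0^2$ on $k_jF$, with $M$ independent of $N$ and $j$. So $k_jF$ projects injectively to the finite-dimensional space $\bigoplus_{\langle n\rangle\le M}V_n$. This is impossible for large $N$.

Next we bound the $k_j$. Let $Z$ range over a compact subset of $\Omega'$. Apply (7) to $\lambda^{s+1/2}v$, and use Lemma 2.1(b) together with $\|v\|^2_{s+1/2}\le\|v\|_s\|v\|_{s+1}$. This gives
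$$\|v\|_{s+1}\le C_s(\|Zv\|_s+\|v\|_s).$$
With Lemma 2.1(a), it follows that for each integer $s\ge0$ the norms $\|v\|_s$ and $\sum_{i=0}^s\|Z^iv\|_0$ are equivalent, uniformly in $Z$.

Apply this to $Z=X_j$ and to $Z=h_j$. Since $k_j$ is unitary and $X_jk_j=k_jh_j$, the operators $k_j^{\pm1}$ are bounded for each $\|\cdot\|_s$, uniformly in $j$.

Put $Y_j=\operatorname{Ad}(k_j^{-1})(X-X_j)$. Then $Y_jv_{\Lambda_a}=k_j^{-1}(X-X_j)k_jv_{\Lambda_a}\to0$ in $V^\infty$. For $y\in\mathfrak g_{-\alpha}$ with $\alpha>0$, and a unit vector $v_{\Lambda_a}$,
$$\|yv_{\Lambda_a}\|^2=(\Lambda_a|\alpha)\|y\|^2\ge c\|y\|^2.$$
The $\Lambda_a$ span $\mathfrak h^*$ and $Y_j$ is Hermitian, so $Y_j\to0$ in $\mathfrak p$. Therefore $\operatorname{Ad}(k_j^{-1})X=h_j+Y_j\to h$, and Step 3 gives $X\in\Omega$.

Since $\Omega'$ is connected, $\Omega=\Omega'$.

**Step 5: stabilizers.** Suppose first that $\operatorname{Ad}(k)d=d$. Then $\operatorname{Ad}(k)$ preserves $\mathfrak h_{\mathbb R}$. By Step 2 it fixes all elements near $d$, hence all of $\mathfrak h$. So $\operatorname{Ad}(k)f_i=c_if_i$, $\operatorname{Ad}(k)e_i=c_i^{-1}e_i$ and $kv_\Lambda=\chi(\Lambda)v_\Lambda$, with scalars of modulus one.

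For a module embedding $\iota:L(\Lambda'')\to L(\Lambda)\otimes L(\Lambda')$, the function $g\mapsto\langle\iota gu,gv\otimes gv'\rangle$ on $K$ has zero derivative, so it is constant. The case $\Lambda''=\Lambda+\Lambda'$ shows that $\chi$ is multiplicative. Hence $\chi$ extends to a character of $P$, and after multiplying $k$ by an element of $T$ we may assume $\chi=1$.

For regular $\Lambda$, the vector $f_iv_\Lambda\otimes v_\Lambda-v_\Lambda\otimes f_iv_\Lambda$ generates a copy of $L(2\Lambda-\alpha_i)$. This embedding gives $c_i=1$. So $k=1$, and the stabilizer of $d$ is $T$.

Now let $k$ fix $h\in\mathcal C$, and put $J=J(h)$. Then $\operatorname{Ad}(k)d\in\mathfrak l_J$. Multiplying $k$ by an element of $K_J$, we may assume that $\operatorname{Ad}(k)d$ lies in $\mathfrak h_{\mathbb R}$ and that the $\alpha_j$, $j\in J$, are nonnegative on it. For small $\varepsilon>0$, the conjugate elements $h+\varepsilon d$ and $h+\varepsilon\operatorname{Ad}(k)d$ both lie in $\mathcal C$. By Step 2 they are equal, so $k\in T$. Thus the stabilizer of $h$ is $K_J$.

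**Step 6: compact subgroups.** Average $d$ over a compact subgroup. The average lies in $\Omega$, because $\Omega$ is open and convex. It is fixed by the subgroup, so Step 5 applies. ∎

### End of the proof of Theorem A(1)

For spherical $J$ put
$$\Omega_J=\{X\in\Omega:J(h(X))\subset J\},\qquad\Sigma_J=\operatorname{Ad}(K_J)\{h\in\mathcal C:J(h)\subset J\}.$$
The $\Omega_J$ form a finite open cover of $\Omega$, and $\Omega_J\cap\Omega_{J'}=\Omega_{J\cap J'}$.

By Theorem B, the map $K\times_{K_J}\Sigma_J\to\Omega_J$ is a continuous bijection. Near $h\in\mathcal C\cap\Omega_J$ its inverse is $X\mapsto[\sigma(X)^{-1},q(X)]$, with $\sigma$ and $q$ taken at $h$. By equivariance it is a homeomorphism.

The set $\Sigma_J$ is star-shaped about any $h\in\mathcal C$ with $J(h)=J$, and $K_J$ fixes such a point. So the projections $\Omega_J\to K/K_J$ are homotopy equivalences, compatible with inclusions of subsets $J$.

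The homotopy colimit of an open cover that is closed under intersections is weakly equivalent to the covered space [DI]. Since $\Omega$ is convex, $\operatorname{hocolim}_JK/K_J$ is weakly contractible. Kitchloo proved that $\operatorname{hocolim}_JK_{\min}/K_J$ is contractible [Ki, §3].

The Borel constructions of these two spaces are therefore weakly equivalent to $BK$ and $BK_{\min}$. The natural map between them is a weak equivalence, because for each $J$ both terms are models of $BK_J$. So $BK_{\min}\to BK$ is a weak equivalence, and hence so is $K_{\min}\to K$. ∎

## 8. Indefinite type

Let $A$ be indecomposable of indefinite type. We use three facts from [K, §§5.4–5.6].

* There is a positive imaginary root $\beta$ of full support with $(\beta|\alpha_i)<0$ for all $i$.
* For large $N$, each $N\beta+\alpha_i$ is an imaginary root.
* Nonzero integer multiples of imaginary roots are roots.

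Let $\mathfrak c$ be the centre of $\mathfrak g$. It is the common kernel of the $\alpha_i$, and it lies in the span of the $\alpha_i^\vee$ [K, Prop. 1.6].

### Growth of iterated brackets

**Lemma 8.1.** *Let $\alpha,\gamma$ be positive roots with $\gamma(d)>\alpha(d)$. Take a unit vector $x\in\mathfrak g_\alpha$ and $0\ne y_0\in\mathfrak g_\gamma$. Put $y_k=(\operatorname{ad}x)^ky_0$ and $a_k=-(\alpha|\gamma+k\alpha)$. If $a_0,\dots,a_k>0$, then*
$$\|y_{k+1}\|^2\ge(a_0+\dots+a_k)\|y_k\|^2>0.$$

*Proof.* Since $[x,x^*]=\nu^{-1}\alpha$, we have $\|y_{k+1}\|^2=\|[x^*,y_k]\|^2+a_k\|y_k\|^2$. For $k\ge1$ we also have $\|y_k\|^2\le\|y_{k-1}\|\,\|[x^*,y_k]\|$. So the ratios $r_k=\|y_{k+1}\|^2/\|y_k\|^2$ satisfy $r_0\ge a_0$ and $r_k\ge r_{k-1}+a_k$. ∎

**Proposition 8.2.** *No complex locally convex Lie group with a smooth exponential function has $\mathfrak g$ as a complex subalgebra of its Lie algebra.*

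*Proof.* Apply the lemma with $\alpha=\beta$ and $\gamma=2\beta$. With $b=-(\beta|\beta)>0$, it gives $\|y_k\|^2\ge(b/2)^k(k!)^2\|y_0\|^2$.

Suppose such a group exists, and choose a continuous linear functional $\ell$ with $\ell(\nu^{-1}\beta)=1$. The function
$$\ell\big([\operatorname{Ad}(\exp zx)y_0,\ \operatorname{Ad}(\exp z'x^*)y_0^*]\big)$$
is entire on $\mathbb C^2$. Its coefficient of $(zz')^k$ has modulus $(k+2)\|y_k\|^2/(k!)^2\ge(b/2)^k\|y_0\|^2$. This is impossible for an entire function. ∎

### Rigidity of automorphisms

A gradation need not be compatible with $*$. We therefore need a version of Theorem 4.1 for non-Hermitian elements.

**Lemma 8.3.** *If $y\in\mathfrak g^\infty$ and $|y|_2$ is small enough, there is $k\in K$ with $\operatorname{Ad}(k)(d+y)=d+z$, where $z_-=0$ and $|z|_0\le C|y|_2$.*

*Proof.* Consider the truncated flow
$$Y'=p_N[B,d+Y],\qquad B=u^*-u,\quad u=Y_-,\qquad Y(0)=p_Ny.$$
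For $-N\le n<0$ it gives $u_n'=-|n|u_n+[B,Y]_n$.

In a term $[B_m,Y_n]$ of negative degree, either both factors come from $u$, or the factor of larger absolute degree does. So for the weights $\omega$ of Section 4, almost everywhere,
$$\tfrac{d}{dt}|u|_\omega\le\big(-\tfrac12+C|Y|_0+C|u|_\omega\big)|u|'_\omega,$$
with $C$ independent of $\omega$ and $N$. Put $\eta=1/(8C)$. If $|u(0)|_\omega<\eta$, then as long as $|Y|_0\le\eta$ we have
$$|u(t)|_\omega+\tfrac14\int_0^t|u|'_\omega\le|u(0)|_\omega.\tag{9}$$
Since $B\in\mathfrak k$, Lemma 2.1(c) also gives
$$\tfrac d{dt}\|Y\|_s\le C_s|B|_{s+2}(1+\|Y\|_s).\tag{10}$$

With $\omega=\langle n\rangle^2$, (9) gives $\int|B|_3\le8|y|_2$. Then (10) with $s=1$ gives $|Y|_0\le C\|Y\|_1\le C|y|_2<\eta$, if $|y|_2$ is small. So the solution exists for all time and keeps this bound.

For each $s$, choose $R$ with $|y|_\omega<\eta$. Then (9) and (10) bound $\int|B|_s$ and $\sup\|Y\|_s$, and hence $\sup\|Y'\|_s$, for every $s$ and uniformly in $N$. By Arzelà–Ascoli, a subsequence converges locally uniformly to a solution of $Y'=[B,d+Y]$ with $B\in\mathcal X$.

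Take $k=E(B)$ and $z=Y(\infty)$. Since $Y_-$ is integrable, $z_-=0$. ∎

Call an automorphism $\varphi$ *standard* if $\varphi\mathfrak h=\mathfrak h$ and
$$\varphi e_i=c_ie_{\pi i},\qquad\varphi f_i=c_i^{-1}f_{\pi i},\qquad|c_i|=1,$$
where $\pi$ is a diagram symmetry. Since $A$ is indecomposable, diagram symmetries preserve its symmetrization and act isometrically on root spaces.

**Proposition 8.4.** *Let $\theta$ be a continuous automorphism of $\mathfrak g^\infty$ with $|\theta d-d|_2$ small enough. Then $\theta=\operatorname{Ad}(k)\varphi$ with $k\in K$ and $\varphi$ standard.*

*Proof.* By Lemma 8.3 we may assume that $\theta d=d+z$, with $z_-=0$ and $|z|_0$ small. We show that $\theta$ is then standard.

**A formal factorization.** Let $\xi\in\theta\mathfrak g_j$, so that $[d+z,\xi]=j\xi$. Let $\xi'$ be the part of $\xi$ in degrees below $-2|j|$. Projecting the equation to those degrees and using (1) gives
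$$\tfrac12|\xi'|_1\le C|z|_0|\xi'|_1.$$
So $\xi'=0$. Thus $\theta$ maps $\mathfrak g$ into the Lie algebra $\hat{\mathfrak g}$ of formal series whose degrees are bounded below.

Put $h=d+z_0$. For small $z$, every root satisfies $|\alpha(h)-\alpha(d)|<|\alpha(d)|/4$. Solving degree by degree, we find $x\in\prod_{n>0}\mathfrak g_n$ with $e^{\operatorname{ad}x}h=d+z$.

The injective homomorphism $\varphi=e^{-\operatorname{ad}x}\theta:\mathfrak g\to\hat{\mathfrak g}$ sends $d$ to $h$. For $j=0,\pm1$, the $j$-eigenspace of $\operatorname{ad}h$ lies in $\mathfrak g_j$. So $\varphi$ maps each of these three spaces onto itself, and is a graded automorphism of $\mathfrak g$. It permutes the simple root spaces. Hence it has the standard form, except that we do not yet know that $|c_i|=1$.

**The scalars have modulus one.** By continuity there is an integer $s\ge0$ with $\|\theta y\|_0\le C\|y\|_s$. For homogeneous $y$, the lowest component of $\theta y$ is $\varphi y$. So for each root $\alpha=\sum k_i\alpha_i$,
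$$\prod|c_i|^{k_i}\le C\langle\alpha(d)\rangle^s.$$
Apply this to all positive and negative multiples of $\beta$ and of $N\beta+\alpha_i$. It gives $|c_i|=1$. Thus $\varphi$ is standard, and
$$\|e^{\operatorname{ad}x}y\|_0\le C\langle\gamma(d)\rangle^s\|y\|\qquad(y\in\mathfrak g_\gamma).\tag{11}$$

**The element $x$ is zero.** Suppose not. Choose a linear functional that is injective on the root lattice and positive on the simple roots. Let $\alpha$ minimize it among the roots with $x_\alpha\ne0$. Put $j=s+1$.

For $y\in\mathfrak g_\gamma$, consider the component of $e^{\operatorname{ad}x}y$ in $\mathfrak g_{\gamma+j\alpha}$. By minimality of $\alpha$, it is $(\operatorname{ad}x_\alpha)^jy/j!$ plus a fixed finite sum of terms with at most $j-1$ brackets each. So (1) and (11) give
$$\|(\operatorname{ad}x_\alpha)^jy\|\le C\langle\gamma(d)\rangle^{j-1}\|y\|\tag{12}$$
for all roots $\gamma$.

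Now apply Lemma 8.1 to $x_\alpha/\|x_\alpha\|$, with $y_0\in\mathfrak g_{N\beta}$ and $N$ large. Since $(\alpha|\beta)<0$, there is $c>0$, independent of $N$, such that $a_k\ge cN$ for $0\le k\le cN$. For $k=\lfloor cN/2\rfloor$ we obtain
$$\|y_{k+j}\|\ge(cN/\sqrt2)^j\|y_k\|>0.$$
But $y_k$ has degree $O(N)$, so this contradicts (12). Hence $x=0$, and $\theta=\varphi$ by density. ∎

### Proof of Theorem C

**The circle action.** Given a gradation, the absolutely summable families $(\xi_k)$ with $\xi_k\in G_k$ form a Fréchet space. Summation is a continuous bijection from it onto $\mathfrak g^\infty$, hence an isomorphism. So $\theta_t\xi=\sum e^{ikt}\xi_k$ defines a continuous action of the circle by continuous automorphisms. Its eigenspaces are the $G_k$.

**A fixed point.** A standard automorphism $\varphi$ preserves $\mathcal C+\mathfrak c$. It maps $\mathfrak k$ into $\mathfrak k+\mathfrak c$, so it normalizes $\operatorname{Ad}K$, by uniqueness in Lemma 3.1. Hence it preserves $\Omega+\mathfrak c$. It also commutes with $*$ on the closure of $[\mathfrak g,\mathfrak g]$.

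By Proposition 8.4, $\theta_t$ has these last two properties for small $t$, and therefore for all $t$. The average of $\theta_td$ is then a fixed point in $\Omega+\mathfrak c$, by Theorem B. After conjugating by $K$, we may assume that this point is $h+z$ with $h\in\mathcal C$ and $z\in\mathfrak c$.

**Reduction to the torus.** Put $J=J(h)$. The circle preserves $\mathfrak l_J$, and acts on the semisimple algebra $\mathfrak s=[\mathfrak l_J,\mathfrak l_J]$ commuting with $*$. This action is generated by an element of $\mathfrak s\cap\mathfrak k$. Conjugating by $K_J$, we may assume that this element lies in $\mathfrak t$.

The circle now fixes the element $h_1\in\mathfrak s\cap\mathfrak h$ with $\alpha_j(h_1)=1$ for $j\in J$. So it fixes $h+z+\varepsilon h_1$, whose centralizer is $\mathfrak h$ for small $\varepsilon>0$. It therefore preserves $\mathfrak h$ and, by continuity, fixes each root. Thus
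$$\theta_te_i=e^{is_it}e_i,\qquad\theta_tf_i=e^{-is_it}f_i,\qquad s_i\in\mathbb Z.$$
The map $\theta_t-1$ sends $\mathfrak h$ into $\mathfrak c$ and kills the coroots, whose span contains $\mathfrak c$. So the action on $\mathfrak h$ is unipotent and periodic, hence trivial. The gradation has type $\mathbf s$.

Conversely, let $h\in\mathfrak h_{\mathbb R}$ have $\alpha_i(h)=s_i\in\mathbb Z$. Each $\mathfrak g_n$ splits orthogonally into $O(\langle n\rangle)$ eigenspaces of $\operatorname{ad}h$, so eigenspace expansions converge absolutely. Hence type $\mathbf s$ is a ℤ-gradation. It is integrable because $\theta_t=\operatorname{Ad}(\exp ith)$.

**Finite-dimensional grading subspaces.** If $\pm h\in\mathcal C$, then $h$ is elliptic, so all $G_k$ are finite-dimensional.

Conversely, suppose $G_0$ is finite-dimensional. We claim that the integers $\beta(wh)$, $w\in W$, are nonzero and all have the same sign. Otherwise $\beta(h')\beta(r_ih')\le0$ for some $h'\in Wh$ and some simple reflection $r_i$. Then $h'$ vanishes at a rational point of the segment from $\beta$ to $r_i\beta$. Root strings are unbroken, so infinitely many multiples of that point are roots. This contradicts $\dim G_0<\infty$.

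Replacing $h$ by $-h$ if necessary, assume the sign is positive. Choose $h'\in Wh$ minimizing $\beta(h')$. Then
$$0\le\beta(r_ih')-\beta(h')=-\alpha_i(h')\beta(\alpha_i^\vee),$$
so $h'$ is dominant. Its centralizer is finite-dimensional, so $h'\in\mathcal C$. The action of $W$ is realized in $K_{\min}$, so the gradation is conjugate to one of the listed types.

**No repetitions.** A gradation determines $h$ modulo $\mathfrak c\cap\mathfrak h_{\mathbb R}$, and $\mathcal C$ is stable under translation by that space. By Theorem B, different listed types of the same sign are not conjugate. If types of opposite sign were conjugate, $\Omega$ would meet $-\Omega$. By convexity it would then contain $0$, which violates (7) because $V$ is infinite-dimensional. ∎

## References

[B] R. E. Borcherds, Monstrous moonshine and monstrous Lie superalgebras, *Invent. Math.* 109 (1992), 405–444.

[CJM] L. Carbone, E. Jurisich, S. H. Murray, A Lie group analog for the Monster Lie algebra, arXiv:2311.11078.

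[DI] D. Dugger, D. Isaksen, Topological hypercovers and $\mathbb A^1$-realizations, *Math. Z.* 246 (2004).

[DNT] P. Deift, T. Nanda, C. Tomei, Ordinary differential equations and the symmetric eigenvalue problem, *SIAM J. Numer. Anal.* 20 (1983).

[F] W. Freyn, Tame Fréchet structures for affine Kac–Moody groups, *Asian J. Math.* 18 (2014), 885–928.

[GN] H. Glöckner, K.-H. Neeb, *Infinite-Dimensional Lie Groups*, arXiv:2602.12362.

[K] V. G. Kac, *Infinite Dimensional Lie Algebras*, 3rd ed., Cambridge University Press, 1990.

[Ki] N. Kitchloo, Dominant K-theory and integrable highest weight representations of Kac–Moody groups, arXiv:0710.0167.

[KP1] V. G. Kac, D. H. Peterson, Unitary structure in representations of infinite-dimensional Lie algebras and a convexity theorem, *Invent. Math.* 76 (1984).

[KP2] V. G. Kac, D. H. Peterson, Defining relations of certain infinite dimensional groups, *Astérisque*, hors série (1985).

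[L] J. Leslie, On a diffeological group realization of certain generalized symmetrizable Kac–Moody Lie algebras, *J. Lie Theory* 13 (2003), 427–442.

[LL] Z. Lei, F. Lin, Global mild solutions of Navier–Stokes equations, *Comm. Pure Appl. Math.* 64 (2011).

[M] J. Milnor, Remarks on infinite-dimensional Lie groups, in *Relativity, Groups and Topology II*, North-Holland, 1984, 1007–1057.

[N] K.-H. Neeb, Semibounded representations and invariant cones in infinite dimensional Lie algebras, *Confluentes Math.* 2 (2010), 37–134.

[NR] Kh. S. Nirov, A. V. Razumov, On ℤ-gradations of twisted loop Lie algebras of complex simple Lie algebras, arXiv preprint, April 2005.

[PS] A. Pressley, G. Segal, *Loop Groups*, Clarendon Press, 1986.

[R] E. Rodriguez-Carrington, Lie groups associated to Kac–Moody Lie algebras: an analytic approach, in *Infinite-Dimensional Lie Algebras and Groups (Luminy–Marseille, 1988)*, World Scientific, 1989.

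[S] K. Suto, Groups associated with unitary forms of Kac–Moody algebras, *J. Math. Soc. Japan* 40 (1988); Exponentials of certain completions of the unitary form of a Kac–Moody algebra, *Proc. Japan Acad. Ser. A* 64 (1988).
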